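\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\CMT}{C_{\mathrm{MT}}}

\title[Simple critical zeros of quadratic $L$-functions]
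{Simple critical zeros of quadratic Dirichlet $L$-functions at bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a bounded interval $I$. Let $m$ run over the nonsquare integers with
$|m|\le X$, and let $\chi_m$ be the primitive character attached to
$\mathbb Q(\sqrt m)$. We prove unconditionally that, if the length of $I$
exceeds an absolute constant and $X$ is large, then more than two thirds of
all the zeros of the functions $L(s,\chi_m)$ with ordinates in $I$ are
simple and lie on the critical line. For an interval of any fixed length,
and with $m$ restricted to squarefree values if desired, the proportion is
at least
\[
 \frac32-\frac1{\sqrt2}\cot\Bigl(\frac1{\sqrt2}\Bigr)-o(1)=0.6725\ldots-o(1)
\]
as $X\to\infty$ outside a set of logarithmic density zero. The corresponding
proportion of distinct zeros is $0.8362\ldots$. The arithmetic input is a
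quadratic large sieve with asymptotic constant one, for arbitrary
coefficients on a block of primes of size up to $X^{1-\eta}$. It is obtained
by determining the sign of the dual term in Poisson summation. An inertia
inequality for Weil's form converts this estimate into the counting bounds.
\end{abstract}

\maketitle

\section{Introduction}

Fix a bounded interval $I\subset\R$ of positive length, and let $X$ tend to
infinity. For an integer $m$ which is not a square, let $\chi_m$ be the
primitive real character attached to $\mathbb Q(\sqrt m)$. We study the
nontrivial zeros $\rho=\beta+i\gamma$ of $L(s,\chi_m)$ for which
\[
 |m|\le X,\qquad \gamma\in I .
\]
A typical member of the family has about $|I|\log X/(2\pi)$ such zeros, all
of which are expected to be simple and to satisfy $\beta=1/2$.

Theorem~\ref{thm:main} gives the Montgomery--Taylor proportion
\[
 \CMT=\frac32-\frac1{\sqrt2}\cot\Bigl(\frac1{\sqrt2}\Bigr)=0.6725\ldots
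\]
for simple zeros on the critical line, and the proportion
$C_d=(1+\CMT)/2=0.8362\ldots$ for distinct zeros. For long fixed intervals
these values are approached for every large $X$. For an arbitrary fixed
interval they are attained for almost all $X$, and for all $X$ under
logarithmic averaging. We know of no earlier unconditional result giving a
positive proportion of simple critical zeros in this family at bounded
height.

The low zeros of quadratic $L$-functions have mostly been studied under the
generalized Riemann hypothesis, as in the work of \"Ozl\"uk--Snyder
\cite{OS} and Gao \cite{Gao}. The unconditional results include
Rubinstein's densities with restricted support \cite{Rub}, Soundararajan's
nonvanishing theorem at the central point \cite{Sou}, and the theorem of
Conrey--Soundararajan on real zeros \cite{CS}. Levinson's method has been
applied to the family of all primitive characters \cite{CIS}, in which the
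real characters have density zero. The constant $\CMT$ goes back to the
conditional work of Montgomery and Taylor \cite{Mon}. The method that removes
the Riemann hypothesis from their argument, by compressing Weil's form to a
finite matrix and applying a rank--trace inequality, is due to an Anthropic
manuscript and to Alp\"oge--Furman \cite{AF}. Hua and Yang \cite{HY} carried
it out in the conductor aspect for all characters to a prime modulus. We use
this method, together with Hua and Yang's deletion of characters having
zeros far from the line.

For real characters the difficulty lies in the second moment. One needs the
mean square of a sum over primes of size up to $X^\lambda$, with the correct
constant. The method gives nothing for $\lambda\le1/2$, and the value $\CMT$
requires $\lambda$ close to $1$. Heath-Brown's large sieve \cite{HB} covers
this range, but with a loss of $X^\epsilon$. Li \cite{Li} removed that loss
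for sums formed from the coefficients of a modular form, using their
functional equation. For sums over primes, the off-diagonal terms are
governed by the zeros of other quadratic $L$-functions.

The proof has three steps. First, we apply Poisson summation and group both
sides by squarefree kernel. As in \cite{HB}, the leading contributions of the
small kernels cancel. Second, we observe that for suitable weights the
remaining dual term is essentially a \emph{negative} quadratic form. Its
part with kernel $1$ is the off-diagonal main term familiar from
\cite{OS,Sou}. Since a mean square is nonnegative, the dual term cannot be
larger than the diagonal, and this removes the factor $X^\epsilon$. The dual
term can then be discarded in an upper bound, which gives the constant one.
Third, we insert the resulting estimate into the rank--trace inequality.
Section~2 reduces the theorem to a statement with fixed parameters,
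Sections~4 and~5 prove the large sieve, and Section~11 records what the
argument leaves open.

\section{Main theorem, notation, and reduction}

\subsection{The families and the main theorem}
Let $\cM(X)$ be the set of nonsquare integers $m$, of either sign, with
$|m|\le X$. Let $\cS(X)$ be the subset of squarefree integers. The letter
$\cF$ stands for either $\cM$ or $\cS$, and
\[
 |\cM(X)|\sim2X,\qquad |\cS(X)|\sim12X/\pi^2 .
\]
Among the nontrivial zeros of $L(s,\chi_m)$ with $\gamma\in I$, let $N(m)$
be the total number with multiplicity, $N_0^s(m)$ the number which are simple
and on the critical line, and $N_d(m)$ the number of distinct ones. Write
$\cN(X)$, $\cN_0^s(X)$ and $\cN_d(X)$ for their sums over $m\in\cF(X)$.

\begin{theorem}[Simple and distinct zeros at bounded height]\label{thm:main}
For either family and every fixed bounded interval $I$ of positive length,
\begin{equation}\label{eq:count}
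 \cN(X)=|\cF(X)|\,\frac{|I|\log X}{2\pi}\{1+o(1)\}.
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item[(i)] For every $\eps_0>0$ there is $T_0$ such that, if $\cF=\cM$ and
$|I|\ge T_0$, then
\[
 \liminf_{X\to\infty}\frac{\cN_0^s(X)}{\cN(X)}\ge\CMT-\eps_0,\qquad
 \liminf_{X\to\infty}\frac{\cN_d(X)}{\cN(X)}\ge C_d-\eps_0 .
\]
\item[(ii)] For either family and every $I$, there is a set
$\mathcal E\subset[2,\infty)$ of logarithmic density zero such that, as
$X\to\infty$ outside $\mathcal E$,
\begin{equation}\label{eq:main}
 \frac{\cN_0^s(X)}{\cN(X)}\ge\CMT-o(1),\qquad
 \frac{\cN_d(X)}{\cN(X)}\ge C_d-o(1).
\end{equation}
\item[(iii)] If each $m$ is given the weight $1/|m|$ in the three sums, then
\eqref{eq:main} holds for either family and every $I$, with no exceptional
set.
\end{enumerate}
\end{theorem}

\subsection{The mean-square estimate}
Write a nonzero integer as $m=m^\flat j^2$ with $m^\flat$ squarefree, and call
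$m^\flat$ its kernel. Then $\chi_m(p)=(m^\flat/p)$ for odd primes $p$, and the
conductor of $\chi_m$ is $|m^\flat|$ or $4|m^\flat|$. Put
\[
 \langle f\rangle_X=\frac1{|\cF(X)|}
 \sum_{\substack{m\in\cF(X)\\ |m^\flat|>X/\log X}}f(m).
\]
This average omits only $O(X/\sqrt{\log X})$ integers.

\begin{theorem}[Large sieve with constant one]\label{thm:sieve}
Fix $\eta,\eps\in(0,1)$ and $C>1$. Let $P\ge P_0(\eta,\eps,C)$, let $a_p$ be
complex numbers indexed by the primes $P<p\le CP$, and put
\[
 \norm a^2=\sum_p|a_p|^2,\qquad
 V(X)=\Bigl\langle\Bigl|\sum_pa_p\chi_m(p)\Bigr|^2\Bigr\rangle_X .
\]
Then, with implied constants depending only on $\eta,\eps,C$:
\begin{enumerate}
\item[(a)] $V(X)\ll\norm a^2$ for every $X\ge P^{1+\eta}$;
\item[(b)] $\displaystyle\int_{P^{1+\eta}}^\infty
 \bigl(V(X)-(1+\eps)\norm a^2\bigr)_+\frac{dX}X\ll\norm a^2$;
\item[(c)] there is $C_0(\eta,\eps)>1$ such that, if $\cF=\cM$ and $C\le C_0$,
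then $V(X)\le(1+\eps)\norm a^2$ for every $X\ge P^{1+\eta}$.
\end{enumerate}
\end{theorem}

\subsection{Auxiliary data and the reduction}
Fix
\[
 0<\lambda<1,\qquad 0<\theta<\tfrac14,\qquad 0<\eps<1,\qquad
 0\ne\psi\in C_c^\infty\bigl((-\tfrac12,\tfrac12)\bigr),
\]
with $\psi$ real and even. Let $J$ be the closed interval concentric with $I$
of length $(1-2\theta)|I|$. For $v=\psi^2$ define
\[
 \kappa_\lambda(v)=
 \frac{\int v^2+\lambda^2\iint|s-s'|v(s)v(s')\,ds\,ds'}
      {\lambda\bigl(\int v\bigr)^2},\qquad
 \Xi=(1-2\theta)\bigl(4-(1+\eps)^2\kappa_\lambda(v)\bigr).
\]
Part (b) of Theorem~\ref{thm:sieve} requires coefficients which do not move
with $X$. We therefore take a large base point $Y$ and work in the range
\begin{equation}\label{eq:range}
 Y\le X\le Y\log Y,\qquad Q=\log Y,\qquad L=\lambda Q .
\end{equation}
Outside Sections~4 and~5, implied constants may depend on $I$ and on the
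fixed data. Little-oh terms refer to $Y\to\infty$ and are uniform in
\eqref{eq:range}. We use two normalizations of the Fourier transform:
\[
 \widehat f(z)=\int_\R f(u)e^{izu}\,du,\qquad
 \widetilde f(\xi)=\int_\R f(x)e^{-2\pi i\xi x}\,dx .
\]

\begin{proposition}[Reduction with fixed data]\label{prop:fixed}
For every large $Y$ there is a function $e_Y\ge0$ on $[Y,Y\log Y]$, with
$\int e_Y(X)\,dX/X\ll1$, such that
\[
 \frac{\cN_0^s(X)}{\cN(X)}\ge\Xi-2-e_Y(X)-o(1),\qquad
 \frac{\cN_d(X)}{\cN(X)}\ge\frac{\Xi-1}2-e_Y(X)-o(1).
\]
If $\cF=\cM$ and $|I|$ is sufficiently large in terms of $\lambda$ and $\eps$,
one may take $e_Y=0$.
\end{proposition}

This is proved in Section~9, and Theorem~\ref{thm:main} is deduced from it
in Section~10.

\section{Cited inputs and the zero count}

We use two results of Heath-Brown. In both, $\chi$ runs over the real
primitive characters of conductor at most $D$, and $\epsilon>0$ is arbitrary.
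By \cite[Corollary~2]{HB},
\begin{equation}\label{eq:HBsieve}
 \sum_\chi\Bigl|\sum_{n\le N}a_n\chi(n)\Bigr|^2
 \ll_\epsilon(DN)^\epsilon(D+N)\sum_{n_1n_2=\square}|a_{n_1}a_{n_2}| .
\end{equation}
By \cite[Theorem~3]{HB}, if $1/2<\sigma\le1$ and $T\ge1$, the total number of
zeros of the functions $L(s,\chi)$ with $\beta>\sigma$ and $|\gamma|\le T$ is
\begin{equation}\label{eq:HBdensity}
 \ll_\epsilon(DT)^\epsilon D^{3(1-\sigma)/(2-\sigma)}T^{(3-2\sigma)/(2-\sigma)} .
\end{equation}

We also use two standard facts about a real primitive character $\chi$ of
conductor $q>1$; see \cite[Chapter~5]{IK}. The number of zeros with
$|\gamma-t|\le1$ is
\begin{equation}\label{eq:local}
 \ll\log\bigl(q(|t|+2)\bigr).
\end{equation}
For $H\in C_c^\infty(\R)$ and $z_\rho=(\rho-1/2)/i$, the explicit formula reads
\begin{equation}\label{eq:explicit}
 \sum_\rho\widehat H(z_\rho)=\int_\R\widehat H(t)\mu_\chi(t)\,dt
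 -\sum_n\frac{\Lambda(n)\chi(n)}{\sqrt n}\{H(\log n)+H(-\log n)\},
\end{equation}
where zeros are repeated according to multiplicity and
\[
 2\pi\mu_\chi(t)=\log\frac q\pi
 +\Re\frac{\Gamma'}{\Gamma}\Bigl(\frac{2-\chi(-1)}4+\frac{it}2\Bigr).
\]

For each fixed $\sigma>1/2$ the exponent of $D$ in \eqref{eq:HBdensity} is
less than one. We may therefore choose $\delta=\delta(Y)\to0$, with
$\delta\ge1/\log\log Y$, so that at most $Y/\log Y$ real primitive characters
of conductor at most $4Y\log Y$ have a zero in the region
\begin{equation}\label{eq:region}
 |\beta-\tfrac12|>\delta,\qquad|\gamma|\le\log Y .
\end{equation}
Call $m\in\cF(X)$ \emph{good} if $|m^\flat|>X/\log X$ and $L(s,\chi_m)$ has no
nontrivial zero in \eqref{eq:region}. Each kernel with $|m^\flat|>X/\log X$
belongs to at most $\sqrt{\log X}$ members of $\cF(X)$. Hence all but $o(X)$
members are good. For good $m$,
\begin{equation}\label{eq:arch}
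 2\pi\mu_{\chi_m}(t)=Q+O\bigl(\log Q+\log(|t|+2)\bigr).
\end{equation}

\begin{lemma}[Zero count]\label{lem:count}
Uniformly for good $m$, one has $N(m)=|I|Q/(2\pi)+o(Q)$. Consequently
\eqref{eq:count} holds.
\end{lemma}

\begin{proof}
Fix $H\in C_c^\infty(\R)$ and put $f=\widehat H$. If $|\gamma|\le\log Y$, then
$f(z_\rho)-f(\gamma)\ll\delta(1+|\gamma|)^{-2}$. By \eqref{eq:local}, the
other zeros contribute $o(Q)$ to the sums of $|f(z_\rho)|$ and of
$|f(\gamma)|$. The prime sum in \eqref{eq:explicit} is $O(1)$, so
\[
 \sum_\rho f(\gamma)=\frac Q{2\pi}\int_\R f+o(Q).
\]
Such functions $f$ are dense in the Schwartz space, and \eqref{eq:local}
extends the formula to every Schwartz function. Smooth majorants and
minorants of the indicator of $I$ give the first assertion. Each of the
$o(X)$ remaining members of the family has $N(m)\ll Q$.
\end{proof}

\section{Poisson summation by squarefree kernels}

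In this section and the next, $\eta$, $C$, $P\ge2$ and $a_p$ are as in
Theorem~\ref{thm:sieve}, and $X\ge P^{1+\eta}$. The symbol $\sum^\flat$ denotes
a sum over squarefree integers of both signs, including $\pm1$. Put
\[
 \cA(k)=\sum_pa_p\leg kp,\qquad K=P^{1-\eta},\qquad
 \omega(x)=\min(1,x^{-1/2}).
\]

For an even real Schwartz function $F$ and $x\ne0$, define
\[
 W_F(x)=\sum_{j\ge1}F(xj^2),\qquad c_F=\int_0^\infty F(t^2)\,dt,\qquad
 R_F(x)=W_F(x)-\frac{c_F}{\sqrt{|x|}} .
\]
We have $4c_F=\int_\R F(x)|x|^{-1/2}dx$, and $|x|^{-1/2}$ is its own Fourier
transform. Therefore
\begin{equation}\label{eq:selfdual}
 c_F=c_{\widetilde F}.
\end{equation}
Poisson summation for $f(t)=F(t^2)$ gives, for $x>0$,
\begin{equation}\label{eq:Rsmall}
 R_F(x)=-\frac{F(0)}2+\frac1{\sqrt x}\sum_{h\ge1}
 \widetilde f\Bigl(\frac h{\sqrt x}\Bigr).
\end{equation}
Use \eqref{eq:Rsmall} for $x\le1$ and the definition for $x\ge1$. For every
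$i\ge0$ this yields
\begin{equation}\label{eq:Rbounds}
 \Bigl(x\frac d{dx}\Bigr)^iR_F(x)\ll\omega(x),\qquad
 \Bigl(x\frac d{dx}\Bigr)^i\Bigl(R_F(x)+\frac{F(0)}2\Bigr)\ll x .
\end{equation}

\begin{proposition}[Regularized Poisson formula]\label{prop:poisson}
With an implied constant depending only on $F,\eta,C$,
\begin{equation}\label{eq:star}
 \frac1X\sumf_{|m|>P}W_F\Bigl(\frac mX\Bigr)|\cA(m)|^2
 =\widetilde F(0)\norm a^2+D_F(X)+O\bigl(P^{-\eta/2}\norm a^2\bigr),
\end{equation}
where
\[
 D_F(X)=\sumf_{|k|\le P}\ \sum_{p,p'}
 \frac{a_p\overline{a_{p'}}}{\sqrt{pp'}}\leg k{pp'}
 R_{\widetilde F}\Bigl(\frac{|k|X}{pp'}\Bigr).
\]
\end{proposition}

\begin{proof}
Let $n=pp'$ with $p\ne p'$. Then
\begin{equation}\label{eq:poisson}
 \sum_{m\ne0}\leg mnF\Bigl(\frac mX\Bigr)
 =\frac X{\sqrt n}\sum_{k\ne0}\leg kn\widetilde F\Bigl(\frac{kX}n\Bigr).
\end{equation}
If $n\equiv1\pmod4$, this is Poisson summation for an even primitive character
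with Gauss sum $\sqrt n$. If $n\equiv3\pmod4$, both sides vanish.

On the left, replace $(m/n)$ by $(m^\flat/n)$. This affects only nonzero
multiples of $p^2$ or $p'^2$, so it costs $O(X/P^2)$. On the right, the same
replacement affects only terms with $|k|>P$. Since $n/X\ll K$, the sum of
$|\widetilde F(kX/n)|$ over $|k|>P$ is smaller than any power of $P$. For the
same reason we may drop the kernels exceeding $P$ on the right. Thus
\[
 \sumf_m\leg mnW_F\Bigl(\frac mX\Bigr)
 =\frac X{\sqrt n}\sumf_{|k|\le P}\leg kn
 W_{\widetilde F}\Bigl(\frac{kX}n\Bigr)+O\Bigl(\frac X{P^2}\Bigr).
\]
Subtract $c_F\sum^\flat_{|k|\le P}(k/n)\sqrt{X/|k|}$ from both sides. By
\eqref{eq:selfdual} the result is
\begin{multline}\label{eq:regular}
 \sumf_{|m|>P}\leg mnW_F\Bigl(\frac mX\Bigr)
 +\sumf_{|m|\le P}\leg mnR_F\Bigl(\frac mX\Bigr)\\
 =\frac X{\sqrt n}\sumf_{|k|\le P}\leg kn
 R_{\widetilde F}\Bigl(\frac{kX}n\Bigr)+O\Bigl(\frac X{P^2}\Bigr).
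\end{multline}

Multiply by $a_p\overline{a_{p'}}/X$ and sum over $p\ne p'$. The error term
contributes $O(\norm a^2/P)$. Since $R_F$ is bounded, \eqref{eq:HBsieve} shows
that the second sum on the left contributes
\[
 \ll\frac1X\sumf_{|m|\le P}\bigl(|\cA(m)|^2+\norm a^2\bigr)
 \ll\frac{P^{1+\eta/2}}X\norm a^2\le P^{-\eta/2}\norm a^2 .
\]
It remains to restore the terms $p=p'$. In $D_F(X)$ they amount to
\[
 \ll\frac{\norm a^2}P\sum_{1\le k\le P}\frac P{\sqrt{kX}}
 \ll P^{-\eta/2}\norm a^2 .
\]
On the left of \eqref{eq:star}, the coefficient of $|a_p|^2$ is
\[
 \frac1X\sumf_{\substack{|m|>P\\ p\nmid m}}W_F\Bigl(\frac mX\Bigr)
 =\frac1X\sum_{m\ne0}F\Bigl(\frac mX\Bigr)
  +O\Bigl(\sqrt{\frac PX}+\frac1P\Bigr)
 =\widetilde F(0)+O(P^{-\eta/2}).\qedhere
\]
\end{proof}

\section{The sign of the dual term and the large sieve}

\subsection{Separation of variables}
Let $\mathfrak B=\mathfrak B(P,C)$ be the least constant such that
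\[
 \sumf_{|k|\le P}\omega\Bigl(\frac{|k|}K\Bigr)
 \Bigl|\sum_{P<p\le CP}b_p\leg kp\Bigr|^2\le\mathfrak B\norm b^2
\]
for all complex $b_p$. From now on $b_p=a_p\sqrt{P/p}$, and
\[
 \mathcal B_t(k)=\sum_pb_p\leg kp\Bigl(\frac pP\Bigr)^{it},\qquad
 y_k=\frac{|k|X}{P^2}.
\]
Note that $y_k\ge|k|/K$, so that $\omega(y_k)\le\omega(|k|/K)$.

Suppose that $|(x\,d/dx)^if(x)|\le\Omega$ for $0\le i\le3$ and
$y/(eC^2)\le x\le ey$. Multiplying $f(ye^{-s})$ by a fixed smooth cutoff in $s$
and applying Fourier inversion gives
\begin{equation}\label{eq:separate}
 f(ye^{-s})=\int_\R r(t)e^{its}\,dt\quad(0\le s\le2\log C),\qquad
 r(t)\ll_C\frac\Omega{(1+|t|)^3}.
\end{equation}
For $C\le2$ the implied constant can be taken to be absolute. With
$s=\log(pp'/P^2)$ it follows that
\begin{equation}\label{eq:separated}
 \sum_{p,p'}b_p\overline{b_{p'}}\leg k{pp'}f\Bigl(\frac{yP^2}{pp'}\Bigr)
 =\int_\R r(t)\,\mathcal B_t(k)\overline{\mathcal B_{-t}(k)}\,dt .
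\end{equation}

\begin{lemma}[Short blocks of primes]\label{lem:freeze}
If $C\le2$, then
\[
 D_F(X)=\frac1P\sumf_{|k|\le P}R_{\widetilde F}(y_k)|\mathcal B_0(k)|^2
 +O_F\Bigl((C-1)\frac{\mathfrak B}P\norm a^2\Bigr).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:separated} with $f=R_{\widetilde F}$ and $y=y_k$. By
\eqref{eq:Rbounds} we may take $\Omega\ll_F\omega(|k|/K)$. Since
$\int r=f(y_k)$, replacing $\mathcal B_{\pm t}$ by $\mathcal B_0$ produces the
stated main term. The coefficients of $\mathcal B_{\pm t}-\mathcal B_0$ have
norm at most $(C-1)|t|\,\norm b$. Cauchy--Schwarz and the definition of
$\mathfrak B$ therefore give
\[
 \sumf_{|k|\le P}\omega\Bigl(\frac{|k|}K\Bigr)
 \Bigl|\mathcal B_t(k)\overline{\mathcal B_{-t}(k)}-|\mathcal B_0(k)|^2\Bigr|
 \le2(C-1)|t|\,\mathfrak B\norm b^2 .
\]
Now integrate against $(1+|t|)^{-3}$.
\end{proof}

\subsection{Removal of the loss}

\begin{proposition}[Bound for the dual form]\label{prop:lossless}
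One has $\mathfrak B(P,C)\ll_{\eta,C}P$.
\end{proposition}

\begin{proof}
Take $F(x)=e^{-\pi x^2}=\widetilde F(x)$ and $X=P^{1+\eta}$, so that
$y_k=|k|/K$. As $F$ is strictly decreasing on $(0,\infty)$,
\[
 -R_F(x)=\int_0^\infty\bigl\{F(xt^2)-F(x\lceil t\rceil^2)\bigr\}\,dt>0 .
\]
This continuous function tends to $1/2$ as $x\to0$ and is asymptotic to
$c_Fx^{-1/2}$ as $x\to\infty$. Hence $-R_F\ge c\,\omega$ with an absolute
$c>0$.

The left side of \eqref{eq:star} is nonnegative, so
$-D_F(X)\le O_\eta(\norm a^2)$ when $C\le2$. In that case
$\norm a^2\le2\norm b^2$, and Lemma~\ref{lem:freeze} gives
\[
 \sumf_{|k|\le P}\omega\Bigl(\frac{|k|}K\Bigr)|\mathcal B_0(k)|^2
 \le\bigl\{O_\eta(P)+A(C-1)\mathfrak B\bigr\}\norm b^2
\]
with an absolute constant $A\ge1$. The vector $b$ is arbitrary, and therefore
$\mathfrak B\le O_\eta(P)+A(C-1)\mathfrak B$. This proves the proposition for
$C\le1+1/(2A)$.

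For general $C$, divide $(P,CP]$ into $O_C(1)$ blocks of this kind and use
Cauchy--Schwarz. This is legitimate because increasing $P$ enlarges both the
range of $k$ and the weights $\omega(|k|/K)$.
\end{proof}

\subsection{The sharp cutoff}
When the cutoff in $m$ is sharp, the dual weight involves Riemann's function
$\sum j^{-2}\sin(xj^2)$. Its treatment by Poisson summation is classical
\cite{Smi}, and a related function occurs for real characters in \cite{CFS}.

\begin{lemma}[Sign for the sharp cutoff]\label{lem:riemann}
For every $x>0$,
\[
 R^*(x):=\sum_{j\ge1}\frac{\sin(xj^2)}{xj^2}-\sqrt{\frac\pi{2x}}<0 .
\]
\end{lemma}

\begin{proof}
For $x\ge2$ the sum is at most $\pi^2/(6x)$, which is less than
$\sqrt{\pi/(2x)}$. For $x<2$ put
\[
 f(t)=\frac{\sin t^2}{t^2}=\int_0^1\cos(st^2)\,ds .
\]
The Fresnel integral, followed by the substitution $u=1/s$, gives
\[
 \widetilde f(\xi)=\sqrt\pi\int_1^\infty
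 u^{-3/2}\cos\Bigl(\pi^2\xi^2u-\frac\pi4\Bigr)du .
\]
In particular $\int_0^\infty f=\sqrt{\pi/2}$. For $A>0$, rotating the contour to
the ray $1+i[0,\infty)$ shows that
$|\int_1^\infty u^{-3/2}e^{iAu}du|\le1/A$. Hence
$|\widetilde f(\xi)|\le\pi^{-3/2}\xi^{-2}$. Both $f$ and $\widetilde f$ are
continuous with quadratic decay, so Poisson summation applies as in
\eqref{eq:Rsmall}. It yields $R^*(x)\le-1/2+\sqrt{\pi x}/6<0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sieve}}
Let $\varrho$ be a smooth probability density supported in $[1,1+\eps/4]$, and
put
\[
 F_0(x)=\int\mathbf 1_{[-s,s]}(x)\varrho(s)\,ds .
\]
If $\cF=\cM$, take $F=F_0$. If $\cF=\cS$, take
$F(x)=\sum_{\alpha\mid\Pi}\mu(\alpha)F_0(\alpha^2x)$, where $\Pi$ is the
product of the primes up to a sufficiently large constant depending on $\eps$.
In the second case
\[
 W_F(x)=\sum_{(j,\Pi)=1}F_0(xj^2),\qquad
 \widetilde F(0)=\widetilde F_0(0)\prod_{\ell\mid\Pi}(1-\ell^{-2}),
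\]
the product being over primes. In both cases the number of members of $\cF(X)$
with kernel $m$ is at most $W_F(m/X)$, and
$0<X\widetilde F(0)\le(1+\eps/2)|\cF(X)|$ for large $X$. Also $X/\log X>P$
when $P$ is large. Proposition~\ref{prop:poisson} therefore gives, for
$P\ge P_0$,
\begin{equation}\label{eq:Vbound}
 V(X)\le\Bigl(1+\frac{3\eps}4\Bigr)\norm a^2+\frac X{|\cF(X)|}D_F(X).
\end{equation}

In the terms of $D_F(X)$ with $y_k\le1$, replace $R_{\widetilde F}$ by
$R_{\widetilde F}+\widetilde F(0)/2$. This adds the nonnegative quantities
$\widetilde F(0)|\mathcal B_0(k)|^2/(2P)$. By \eqref{eq:Rbounds}, formula
\eqref{eq:separated} now applies to every $k$ with $\Omega\ll\vartheta(y_k)$,
where $\vartheta(y)=\min(y,y^{-1/2})$. Hence
\begin{equation}\label{eq:Dplus}
 D_F(X)_+\ll\frac1P\int_\R\ \sumf_{|k|\le P}
 \vartheta\Bigl(\frac{|k|X}{P^2}\Bigr)|\mathcal B_t(k)|^2
 \frac{dt}{(1+|t|)^3}.
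\end{equation}
The sums $\mathcal B_t(k)$ do not depend on $X$, and
\[
 \vartheta(y_k)\le\omega\Bigl(\frac{|k|}K\Bigr),\qquad
 \int_{P^{1+\eta}}^\infty\vartheta\Bigl(\frac{|k|X}{P^2}\Bigr)\frac{dX}X
 \le3\,\omega\Bigl(\frac{|k|}K\Bigr).
\]
Parts (a) and (b) follow from \eqref{eq:Vbound}, \eqref{eq:Dplus} and
Proposition~\ref{prop:lossless}.

For (c), the transform of $\mathbf 1_{[-s,s]}$ is $\sin(2\pi s\xi)/(\pi\xi)$.
Lemma~\ref{lem:riemann} thus gives
\[
 R_{\widetilde F_0}(y)=\int2sR^*(2\pi sy)\varrho(s)\,ds<0\qquad(y>0).
\]
By Lemma~\ref{lem:freeze} and Proposition~\ref{prop:lossless}, we obtain
$D_{F_0}(X)\le O_{\eta,\eps}(C-1)\norm a^2$ for $C\le2$. Inserting this into
\eqref{eq:Vbound} proves (c). \qed

\section{The explicit formula on the sampled window}

We return to the notation \eqref{eq:range}. Put
\[
 \Delta=\theta|I|,\qquad h=e/\Delta,\qquad \nu=\lceil L\sqrt\delta\,\rceil .
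\]
Let $\phi$ be the convolution of $u\mapsto\psi(u/L)$ with $\nu$ copies of the
uniform probability density on $[-h,h]$. It is smooth, real and even, and it
depends on $Y$ but not on $X$. Since $\nu h=o(L)$, we have
$\phi(Ls)\to\psi(s)$ uniformly. For the same reason $\phi$ is supported in
$|u|\le(1-c)L/2$ for a fixed $c>0$. Moreover,
\begin{equation}\label{eq:decay}
 |\widehat\phi(z)|\ll Le^{L|\Im z|/2}(h|z|)^{-\nu}.
\end{equation}

Let $\tau_k=2\pi k/L$ and $\cK=\{k\in\Z:\tau_k\in J\}$, so that
$d:=|\cK|=|J|L/(2\pi)+O(1)$. Define
\[
 Z=L\int\phi^2\sim L^2\int v,\qquad
 \mathbf u(z)=Z^{-1/2}\bigl(\widehat\phi(z-\tau_k)\bigr)_{k\in\cK}.
\]
Then $\mathbf u(\bar z)=\overline{\mathbf u(z)}$. Bessel's inequality on
$[-L/2,L/2]$ gives
\begin{equation}\label{eq:unit}
 \norm{\mathbf u(t)}\le1\qquad(t\in\R).
\end{equation}
Following \cite{AF,HY}, we attach to $m$ the real symmetric matrix
\[
 M_m=\sum_{\gamma\in I}\mathbf u(z_\rho)\mathbf u(z_\rho)^{\mathsf T},
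\]
where the sum runs over the nontrivial zeros of $L(s,\chi_m)$ with
multiplicity. Its arithmetic counterpart is the matrix $B_m$ with entries
\begin{equation}\label{eq:B}
 (B_m)_{k\ell}=\frac1Z\int\phi(y)e^{i(\tau_\ell-\tau_k)y}
 \bigl\{Q\phi(y)-S_m(\tau_k,y)\bigr\}\,dy,
\end{equation}
where
\[
 S_m(t,y)=\sum_n\frac{\Lambda(n)\chi_m(n)}{\sqrt n}
 \bigl\{\phi(y+\log n)n^{-it}+\phi(y-\log n)n^{it}\bigr\}.
\]

\begin{lemma}[Localization]\label{lem:localize}
Uniformly for good $m$, the operator norm of $M_m-B_m$ is $o(1)$.
\end{lemma}

\begin{proof}
The product $\widehat\phi(z-\tau_k)\widehat\phi(z-\tau_\ell)$ is the transform
of
\[
 H(x)=\int\phi(y+x)\phi(y)e^{-i\tau_k(y+x)}e^{i\tau_\ell y}\,dy,
\]
and its integral over $\R$ is $2\pi H(0)$. By \eqref{eq:explicit},
\begin{equation}\label{eq:difference}
 M_m-B_m=\int_\R\mathbf u(t)\mathbf u(t)^{\mathsf T}
 \Bigl(\mu_{\chi_m}(t)-\frac Q{2\pi}\Bigr)dt
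 -\sum_{\gamma\notin I}\mathbf u(z_\rho)\mathbf u(z_\rho)^{\mathsf T}.
\end{equation}
If $\Re z\notin I$, then $\dist(\Re z,J)\ge\Delta$, and \eqref{eq:decay} gives
\begin{equation}\label{eq:tail}
 \norm{\mathbf u(z)}^2\ll Le^{L|\Im z|-2\nu}
 \Bigl(\frac\Delta{\dist(\Re z,J)}\Bigr)^{2\nu}.
\end{equation}
A zero with $|\gamma|\le\log Y$ has $|\Im z_\rho|\le\delta$. By
\eqref{eq:local}, these zeros contribute $O(L^2e^{-L\sqrt\delta})=o(1)$ to the
norm of the sum in \eqref{eq:difference}. For the other zeros use
$|\Im z_\rho|\le1/2$. Their contribution is
\[
 \ll L^2\exp\bigl\{L/2-(2\nu-2)(\log\log Y-O(1))\bigr\}=o(1),
\]
because $\nu\ge L(\log\log Y)^{-1/2}$.

By \eqref{eq:arch} and \eqref{eq:tail}, the part $t\notin I$ of the integral
also has norm $o(1)$. For a unit vector $\mathbf c$, Plancherel's theorem gives
\[
 \int_\R|\mathbf c^{\mathsf T}\mathbf u(t)|^2dt
 =\frac{2\pi}Z\int\phi(y)^2\Bigl|\sum_kc_ke^{-i\tau_ky}\Bigr|^2dy\ll\frac1L .
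\]
Hence the part $t\in I$ has norm $O(L^{-1}\log Q)$.
\end{proof}

\section{The prime-side moments}

If $\phi(y)\ne0$, only integers with $\log n\le(1-c)L$ occur in $S_m(t,y)$.
Every block of primes below therefore has $P\le Y^\lambda$, and
Theorem~\ref{thm:sieve} applies with $\eta=1-\lambda$. We shall use the
elementary bounds
\begin{equation}\label{eq:chebyshev}
 \sum_{P<p\le CP}\frac{\log^2p}p\ll_C\log(2P),\qquad
 \sum_{\substack{P<p^j\le CP\\ j\ge2}}\frac{\log p}{p^{j/2}}\ll_C1 .
\end{equation}

\begin{proposition}[First moment]\label{prop:first}
Uniformly for $\phi(y)\ne0$,
\begin{equation}\label{eq:linear}
 \Bigl\langle\Bigl|\sum_{k\in\cK}S_m(\tau_k,y)\Bigr|\Bigr\rangle_X\ll L^{3/2}.
\end{equation}
Consequently $\bigl\langle\,\bigl|\tr B_m-|J|Q/(2\pi)\bigr|\,\bigr\rangle_X\ll L^{1/2}$.
\end{proposition}

\begin{proof}
Summing a geometric progression gives $\sum_kn^{\pm i\tau_k}\ll L/\log n$ for
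$0<\log n\le(1-c)L$. By Theorem~\ref{thm:sieve}(a), Cauchy--Schwarz and
\eqref{eq:chebyshev}, the block $j<\log n\le j+1$ contributes
$O(L(j+1)^{-1/2})$ to \eqref{eq:linear}. For the finitely many blocks below
$P_0$ this bound is trivial. Summation over $0\le j\le L$ proves
\eqref{eq:linear}. The second assertion follows from
\[
 \tr B_m=\frac{dQ}L-\frac1Z\int\phi(y)\sum_{k\in\cK}S_m(\tau_k,y)\,dy .\qedhere
\]
\end{proof}

\begin{proposition}[Second moment]\label{prop:second}
The Frobenius norm of $B_m$ satisfies $\langle\norm{B_m}_F^2\rangle_X\ll Q$ and
\[
 \bigl\langle\norm{B_m}_F^2\bigr\rangle_X
 \le\frac{|J|Q}{2\pi}\bigl\{(1+\eps)^2\kappa_\lambda(v)+e_Y(X)+o(1)\bigr\},
\]
where $e_Y$ is uniformly bounded and has the properties stated in
Proposition~\ref{prop:fixed}.
\end{proposition}

\begin{proof}
Apply Bessel's inequality to the index $\ell$ in \eqref{eq:B}. This gives
\begin{equation}\label{eq:bessel}
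 \norm{B_m}_F^2\le\frac L{Z^2}\sum_{k\in\cK}\int\phi(y)^2
 \bigl|Q\phi(y)-S_m(\tau_k,y)\bigr|^2dy .
\end{equation}
Expand the square. The term $Q^2\phi^2$ contributes
\begin{equation}\label{eq:archterm}
 \frac{|J|Q}{2\pi}\cdot\frac{\int v^2}{\lambda(\int v)^2}+o(Q).
\end{equation}
By \eqref{eq:linear}, the cross term has mean $O(L^{1/2})$.

To treat $|S_m|^2$, choose $g\in C_c^\infty(\R)$ with
\[
 |\widehat g|\ge1\ \text{on }J,\qquad
 2\pi\int|g|^2=\int|\widehat g|^2\le(1+\eps)|J| .
\]
For an interval of length one, such a function exists because $C_c^\infty$ is
dense in the Schwartz space. The general case follows by dilation and
modulation. Thus $g$ is supported in an open interval of length $\log C$,
where $\log C\ll_\eps1/|J|$.

Write $S_m(t,y)=\sum_xc_xe^{-itx}$, with $x$ running over the numbers
$\pm\log n$. Any two frequencies which occur differ by at most $(1-c)L$, while
the transform of $|\widehat g|^2$ has bounded support. Poisson summation over
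the lattice $\{\tau_k\}$ therefore leaves only the zero mode. By Plancherel's
theorem, as in Gallagher's lemma \cite{Gal},
\begin{equation}\label{eq:gallagher}
\begin{aligned}
 \sum_{k\in\cK}|S_m(\tau_k,y)|^2
 &\le\sum_{k\in\Z}|\widehat g(\tau_k)S_m(\tau_k,y)|^2
 =\frac L{2\pi}\int|\widehat g(t)S_m(t,y)|^2dt\\
 &=L\int\Bigl|\sum_xc_xg(u+x)\Bigr|^2du .
\end{aligned}
\end{equation}
The last integral is over a range of length $O(L)$.

Let $u_0$ be a large constant. For $|u|\le u_0$ the inner sum is $O(1)$. For
$|u|>u_0$ only one sign of $x$ occurs, and by \eqref{eq:chebyshev} the inner
sum equals $\sum_pa_p\chi_m(p)+O(1)$, where
\[
 a_p=a_p(u,y)=\frac{\log p}{\sqrt p}\,\phi(y\pm\log p)\,g(u\pm\log p).
\]
These coefficients are supported on one block $(P,CP]$ with $P\ge P_0$. They
satisfy $\norm a^2\ll L$ and do not depend on $X$. Let $V_{u,y}(X)$ be the
corresponding mean square, and put
\[
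 E(X,y)=\int_{|u|>u_0}\bigl(V_{u,y}(X)-(1+\eps)\norm{a(u,y)}^2\bigr)_+du .
\]
Parts (a) and (b) of Theorem~\ref{thm:sieve} give
\begin{equation}\label{eq:excess}
 E(X,y)\ll L^2,\qquad\int_Y^{Y\log Y}E(X,y)\frac{dX}X\ll L^2 .
\end{equation}
If $\cF=\cM$ and $|I|$ is so large that $C\le C_0(1-\lambda,\eps)$, then $E=0$
by part (c).

By part (a), the terms $O(1)$ change the mean of \eqref{eq:gallagher} by
$O(L^{5/2})$. The prime number theorem gives
\[
 \sum_\pm\sum_p\frac{\log^2p}p\,\phi(y\pm\log p)^2
 =L^2\int\Bigl|s-\frac yL\Bigr|v(s)\,ds+o(L^2).
\]
It follows that
\[
 \Bigl\langle\sum_{k\in\cK}|S_m(\tau_k,y)|^2\Bigr\rangle_X
 \le(1+\eps)^2\frac{|J|L^3}{2\pi}\int\Bigl|s-\frac yL\Bigr|v(s)\,ds
 +LE(X,y)+o(L^3).
\]
Insert this into \eqref{eq:bessel} and add \eqref{eq:archterm}. We obtain the
proposition with
\[
 e_Y(X)=\frac{2\pi}{|J|Q}\cdot\frac{L^2}{Z^2}\int\phi(y)^2E(X,y)\,dy .
\]
The required properties of $e_Y$ follow from \eqref{eq:excess}.
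\end{proof}

\section{The inertia certificate}

The next inequality is the one used in \cite{AF} and \cite[Section~8]{HY}. We
include a short proof.

\begin{lemma}[Rank--trace inequality]\label{lem:rank}
Let $M=G+R$, where $G$ and $R$ are real symmetric. Suppose that $G$ is
positive semidefinite, with rank and trace at most $s$, and that $R$ has at
most $b$ positive eigenvalues. Then
\[
 4\tr M-\norm M_F^2\le3s+4b .
\]
\end{lemma}

\begin{proof}
Let $\Pi_1$ be the orthogonal projection onto the positive spectral subspace
of $R$, and let $\Pi_2$ be the orthogonal projection onto the range of
$(1-\Pi_1)G$. These projections are orthogonal to each other, and their ranks
are at most $b$ and $s$. Put $\Pi_3=1-\Pi_1-\Pi_2$, so that $\Pi_3G=0$.
Expanding $\norm{M-2\Pi_1-\Pi_2}_F^2\ge0$ gives
\[
 4\tr M-\norm M_F^2\le2\tr(M\Pi_2)+4\tr(M\Pi_3)+4b+s .
\]
The matrix $R$ is negative semidefinite on the range of $1-\Pi_1$. Hence
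$\tr(M\Pi_3)\le0$ and $\tr(M\Pi_2)\le\tr G\le s$.
\end{proof}

\begin{proposition}[Counting inequalities]\label{prop:certificate}
For every $m$, with $U_m=4\tr M_m-\norm{M_m}_F^2$,
\[
 N_0^s(m)\ge U_m-2N(m),\qquad 2N_d(m)\ge U_m-N(m).
\]
\end{proposition}

\begin{proof}
Let $s=N_0^s(m)$, and let $G$ be the part of $M_m$ coming from the simple
critical zeros. By \eqref{eq:unit} it satisfies the hypotheses of
Lemma~\ref{lem:rank}.

A multiple critical zero contributes a matrix of rank at most one. The zeros
off the line occur in pairs $\{\rho,1-\bar\rho\}$ with equal ordinates and
multiplicities. If $\mathbf u(z_\rho)=\mathbf x+i\mathbf y$, such a pair
contributes a positive multiple of
$\mathbf x\mathbf x^{\mathsf T}-\mathbf y\mathbf y^{\mathsf T}$. Let $b$ be the
number of distinct multiple critical zeros plus the number of distinct pairs.
Then $M_m-G$ is bounded above by a positive semidefinite matrix of rank at
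most $b$, so it has at most $b$ positive eigenvalues.

Thus $U_m\le3s+4b$. Both assertions follow from $N(m)\ge s+2b$ and
$N_d(m)\ge s+b$.
\end{proof}

\section{Proof of the reduction: assembly}

\begin{proof}[Proof of Proposition~\ref{prop:fixed}]
The matrices have size $d\ll Q$. For good $m$, Lemma~\ref{lem:localize}
therefore gives
\[
 \tr M_m=\tr B_m+o(Q),\qquad\norm{M_m}_F\le\norm{B_m}_F+o(Q^{1/2}).
\]
Every good $m$ occurs in the average $\langle\cdot\rangle_X$, and all but
$o(X)$ members of $\cF(X)$ are good. Propositions~\ref{prop:first}
and~\ref{prop:second}, together with Cauchy--Schwarz, yield
\begin{align*}
 \frac1{|\cF(X)|}\sum_{m\ \mathrm{good}}U_m
 &\ge\frac{|J|Q}{2\pi}\bigl\{4-(1+\eps)^2\kappa_\lambda(v)-e_Y(X)-o(1)\bigr\}\\
 &\ge\frac{|I|Q}{2\pi}\bigl\{\Xi-e_Y(X)-o(1)\bigr\}.
\end{align*}
Sum Proposition~\ref{prop:certificate} over the good $m$. The inequalities
remain true when the three zero counts are extended to all of $\cF(X)$.
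Division by \eqref{eq:count} completes the proof.
\end{proof}

\section{Proof of the main theorem: choice of the window}

We use the Montgomery--Taylor profile $v_*(s)=\cos(\sqrt2s)$ on $[-1/2,1/2]$.
The even function
\[
 v_*(s)+\int_{-1/2}^{1/2}|s-s'|v_*(s')\,ds'
\]
has second derivative zero on this interval, so it is constant. Its value at
$s=1/2$ is $\cos(1/\sqrt2)+\frac12\int v_*$, and
$\int v_*=\sqrt2\sin(1/\sqrt2)$. Integrating against $v_*$ gives
\[
 \kappa_1(v_*)=\frac12+\frac1{\sqrt2}\cot\Bigl(\frac1{\sqrt2}\Bigr)=2-\CMT .
\]
The function $v_*$ is a limit in $L^2$ of squares of admissible windows
$\psi$. Given $\eps_0>0$, we may therefore fix $\lambda,\theta,\eps,\psi$,
independently of $I$, so that
\[
 \Xi\ge2+\CMT-\eps_0/3 .
\]

Part (i) is now the case $e_Y=0$ of Proposition~\ref{prop:fixed}, with $X=Y$.

For (ii), let $\mathcal E(\eps_0)$ be the set of $X$ at which one of the two
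ratios falls below its target by more than $\eps_0$. For large $Y$, every such
$X$ in $[Y,Y\log Y]$ has $e_Y(X)\ge\eps_0/3$. Hence $\mathcal E(\eps_0)$ has
bounded measure, with respect to $dX/X$, in each of these intervals. The
intervals themselves have measure $\log\log Y\to\infty$, so
$\mathcal E(\eps_0)$ has logarithmic density zero. If $X_n$ increases
sufficiently quickly, then
\[
 \mathcal E=\bigcup_{n\ge1}\bigl(\mathcal E(1/n)\cap[X_n,X_{n+1})\bigr)
\]
also has logarithmic density zero, and \eqref{eq:main} holds outside it.

For (iii), partial summation gives
\[
 \sum_{m\in\cF(X)}\frac{N_0^s(m)}{|m|}
 =\int_2^X\cN_0^s(x)\frac{dx}{x^2}+O(\log X),
\]
and likewise for the other two counts. By \eqref{eq:count}, the weighted total
count has order $\log^2X$, while the set $\mathcal E$ contributes
$o(\log^2X)$ to each integral. Thus (iii) follows from (ii), and
Theorem~\ref{thm:main} is proved. \qed

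\section{Uniformity and limitations}

\subsection*{The exceptional set}
By \eqref{eq:Dplus}, an excess in the mean square can come only from dual
kernels of size about $P^2/X$. Proposition~\ref{prop:lossless} bounds the total
contribution of all kernels, so an excess is rare as $X$ varies. To exclude it
at a prescribed $X$ we used Lemma~\ref{lem:riemann}. That step requires short
blocks of primes, and hence a long interval $I$. It also requires the family
$\cM$, because the squarefree sieve introduces signs. We have not proved that
$\mathcal E$ can be taken to be empty in part (ii).

\subsection*{Shrinking intervals}
All constants may depend on $I$. Intervals of length close to $1/\log X$ would
require a quantitative choice of $\delta$, which \eqref{eq:HBdensity} does not
provide. The theorem accordingly says nothing about the central point itself.

\section{Conclusion}

In every sufficiently long fixed range of heights, more than two thirds of the
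zeros of the functions $L(s,\chi_m)$, with $m$ a nonsquare and $|m|\le X$, are
simple and lie on the critical line once $X$ is large. Under logarithmic
averaging, the proportions $\CMT$ and $C_d$ hold in every fixed interval, with
each quadratic field counted once if desired. These are statements about
family totals and give no bound for an individual character.

\begin{thebibliography}{99}

\bibitem{AF} Alp\"oge and Furman, preprint (2026) on simple critical zeros of
the zeta function, giving an account of an earlier Anthropic manuscript; see
\cite[Section~1]{HY} for the history.

\bibitem{CFS} J.~B. Conrey, D.~W. Farmer and K.~Soundararajan,
\emph{Transition mean values of real characters}, J. Number Theory
\textbf{82} (2000), 109--120.

\bibitem{CIS} J.~B. Conrey, H.~Iwaniec and K.~Soundararajan,
\emph{Critical zeros of Dirichlet $L$-functions}, J. Reine Angew. Math.
\textbf{681} (2013), 175--198.

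\bibitem{CS} J.~B. Conrey and K.~Soundararajan, \emph{Real zeros of quadratic
Dirichlet $L$-functions}, Invent. Math. \textbf{150} (2002), 1--44.

\bibitem{Gal} P.~X. Gallagher, \emph{A large sieve density estimate near
$\sigma=1$}, Invent. Math. \textbf{11} (1970), 329--339.

\bibitem{Gao} P.~Gao, \emph{$n$-level density of the low-lying zeros of
quadratic Dirichlet $L$-functions}, Int. Math. Res. Not. (2014), 1699--1728.

\bibitem{HB} D.~R. Heath-Brown, \emph{A mean value estimate for real character
sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{HY} Z.~Hua and X.~Yang, \emph{Simple and distinct zeros in a
prime-modulus Dirichlet family from near-microscopic to polylogarithmic
heights}, arXiv:2608.16034.

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory},
Amer. Math. Soc. Colloq. Publ. \textbf{53}, 2004.

\bibitem{Li} X.~Li, \emph{Moments of quadratic twists of modular
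$L$-functions}, Invent. Math. \textbf{237} (2024), 697--733.

\bibitem{Mon} H.~L. Montgomery, \emph{Distribution of the zeros of the Riemann
zeta function}, Proc. Internat. Congress of Mathematicians (Vancouver, 1974),
vol.~1, 379--381.

\bibitem{OS} A.~E. \"Ozl\"uk and C.~Snyder, \emph{On the distribution of the
nontrivial zeros of quadratic $L$-functions close to the real axis}, Acta
Arith. \textbf{91} (1999), 209--228.

\bibitem{Rub} M.~Rubinstein, \emph{Low-lying zeros of $L$-functions and random
matrix theory}, Duke Math. J. \textbf{109} (2001), 147--181.

\bibitem{Smi} A.~Smith, \emph{The differentiability of Riemann's functions},
Proc. Amer. Math. Soc. \textbf{34} (1972), 463--468.

\bibitem{Sou} K.~Soundararajan, \emph{Nonvanishing of quadratic Dirichlet
$L$-functions at $s=\frac12$}, Ann. of Math. (2) \textbf{152} (2000),
447--488.

\end{thebibliography}

\end{document}
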